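# Synchronization for KPZ at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the KPZ equation on the torus $\mathbb T^d$, driven by a Gaussian noise that is white in time. We prove exponential synchronization and a one force, one solution principle with constants that depend only on second moment bounds at small scales, and not on the regularity of the noise. The result reaches critical equations. It covers space-time white noise in $d=2$ throughout the critical window, where we construct the stochastic heat flow on the torus and show that it has a unique invariant measure modulo constants. It also covers small scale-invariant noise in $d\ge3$.

## Introduction

We are interested in the longtime behavior of the Kardar–Parisi–Zhang (KPZ) equation
$$\partial_th=\Delta h+|\nabla h|^2+\dot W-\tfrac12V(0),\qquad (t,x)\in(0,\infty)\times\mathbb T^d,\tag{1}$$
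where $W$ is a Wiener process in time with spatial covariance $V$. The Cole–Hopf transform $u=e^h$ turns it into the Itô equation
$$du=\Delta u\,dt+u\,dW.\tag{2}$$
Solutions *synchronize* if any two of them, driven by the same noise, approach each other up to an additive constant. A *one force, one solution* principle (1F1S) holds if solutions started in the remote past converge, again up to constants, to a single stationary solution.

Both properties go back to Sinai [Si] for smooth forcing. Rosati [Ro] derived them from Birkhoff's contraction theorem for ergodic noises such that (2) has a kernel with pointwise upper and lower bounds, and verified this for space-time white noise in $d=1$. Gu and Komorowski obtained moment versions by a Doeblin argument, see [GK]. In one dimension the theory has since been extended to several slopes [CGS] and to the real line [JRS]. On the torus, these arguments take their rate from pointwise bounds on the kernel, which confines them to subcritical equations.

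The growth of a surface, that is $d=2$ with space-time white noise, is critical. Let the noise be mollified at scale $\varepsilon$ and have strength $\beta$, with
$$4\pi/\beta^2=\log(1/\varepsilon)-\theta+o(1),\qquad\theta\in\mathbb R.\tag{3}$$
On the plane, the solution of (2) then converges to the critical stochastic heat flow of Caravenna, Sun and Zygouras [CSZ1, Ts].

On one hand, much is known about this flow, including its moments [BC, GQT], its positivity [CT, Na] and its local extinction at large times [CT, BCT]. On the other hand, it is a singular measure [CSZ2], so that neither the height nor the kernel survives as a function. We know of no earlier result on invariant measures or synchronization for it.

We show that synchronization persists at criticality. On $\mathbb T^2$, under (3) and for $t\ge1$,
$$\mathbb E\sup_{h^1(0),\,h^2(0)}\ \inf_{a\in\mathbb R}\|h^1(t)-h^2(t)-a\|_\infty\le Ce^{-ct},\tag{4}$$
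with $C,c>0$ independent of $\varepsilon$. Moreover, the flows converge as $\varepsilon\to0$. In the limit the *difference* of two heights is a Hölder continuous function of any exponent below one, and (4) still holds. The limit satisfies 1F1S and has a unique invariant measure. The stationary solutions and the growth rates of (1) converge to those of the limit. All of this is Theorem 6.1.

These results are instances of Theorems 5.1 and 5.2, which hold in any dimension under two conditions:

1. Near the origin, $V$ is dominated by a small multiple of $|z|^{-2}$.
2. At short times, the solution started from $u=1$ has small variance when averaged on the diffusive scale.

In $d\ge3$ this includes a periodic version of the critical noise of Mueller and Tribe [MT]. It also shows that the weakly forced KPZ equation on a torus of side $L$ synchronizes in time $O(L^2)$. We do not treat the whole space or strong disorder beyond the window (3), and we do not optimize the rate.

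As in [Ro], the conclusion is drawn from Birkhoff's theorem. That theorem involves only the cross ratios of the kernel, and we show that the divergent part of the kernel is a product $a(x)b(y)$, which cancels in them.

The proof has three steps. First, Lê's stochastic sewing [Lê] turns second moments into higher moments, and a stopping argument gives negative moments of the total mass. Second, the exterior product of two solutions contracts at every scale, as in Campanato's iteration. Third, the shear invariance of the noise gives a lower bound through a log-convexity in the spirit of Wang's Harnack inequality [Wa]. The limit is constructed by Lindeberg's method, in the form introduced by Tsai [Ts].

## 1. Notations

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and identify functions on it with periodic functions. For $z\in\mathbb T^d$, $|z|$ is the distance to the origin. We write $\langle f,\phi\rangle=\int f\phi$, $\langle f\rangle=\langle f,1\rangle$ and $f^\pi=f/\langle f\rangle$, also for measures. The norm of $L^p(\mathbb T^d)$ is $\|\cdot\|_p$ and the Hölder seminorm is $[\cdot]_\alpha$.

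The semigroup $P_t=e^{t\Delta}$ has kernel $g_t$, and $g_t\le(t'/t)^{d/2}g_{t'}$ for $t\le t'$. Let $B,B'$ be independent Brownian motions in $\mathbb R^d$ with generator $\Delta$, started at $0$. Their expectation is $\mathbf E$, and $Y=B-B'$.

Fix $\sigma=1/8$ and $p=2q\ge128$, with conjugate exponent $p'$. Constants in $\lesssim$ depend only on $d$ and $p$, unless a subscript indicates otherwise.

Scales $\ell\le1$ are powers of two. A weight $w>0$ is *admissible at scale $\ell$* if $w(y)\le e^{(d+1)|y-y'|/\ell}w(y')$ for all $y,y'$. In that case
$$\|wP_tf\|_p+t\|w\Delta P_tf\|_p\lesssim\|wf\|_p,\qquad t\le4\ell^2.\tag{1.1}$$
With $\mathcal R_\ell=\{2^{-j}\ell^2:j\ge0\}$, define
$$\|f\|_{w,\ell}=\Big(\sum_{r\in\mathcal R_\ell}r^{\sigma q}\|wP_rf\|_p^p\Big)^{1/p}.$$
Then $\|\cdot\|_*=\|\cdot\|_{1,1}$ is a norm on the Besov space $B^{-\sigma}_{p,p}$. Let $\|\cdot\|_{**}$ be the same norm with $\sigma/2$ in place of $\sigma$. Sets bounded for $\|\cdot\|_{**}$ are relatively compact for $\|\cdot\|_*$, and for $r\le1$
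$$\|P_rf\|_p\lesssim r^{-\sigma/2}\|f\|_*,\qquad\|f-P_rf\|_*\lesssim r^{\sigma/4}\|f\|_{**}.\tag{1.2}$$

## 2. Setting

Let $V$ be smooth, nonnegative and positive definite on $\mathbb T^d$. Let $W$ be a two-sided Wiener process with covariance $V$, whose increments generate the filtration $(\mathcal F_t)$. Put $|f|_V^2=\iint V(x-x')f(x)f(x')$, so that $\int\langle f_t,dW_t\rangle$ has bracket $\int|f_t|_V^2dt$.

The solution operator $Z_{s,t}$ of (2) is given by the Feynman–Kac formula
$$Z_{0,t}f(y)=\mathbf E\Big[f(y+B_t)\exp\Big(\int_0^tW(da,y+B_{t-a})-\tfrac12V(0)t\Big)\Big].\tag{2.1}$$
We use the following standard facts.

- The operators form a flow with stationary independent increments.
- $Z_{s,t}f=\int f(x)K_{s,t}(x,\cdot)dx$ for a continuous, strictly positive kernel.
- The adjoint of $Z_{s,t}$ has the same law as $Z_{s,t}$.
- $\sup_{t\le1}\mathbb E\|Z_{0,t}f\|_p^p\lesssim_V\|f\|_p^p$. This serves only to show that certain quantities are finite.

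**Assumption 2.1.** For given $\eta>0$ and $r_0\in(0,1]$:

(i) $V(z)\le\eta\,(|z|^{-2}+r_0^{-1})$ for all $z$.

(ii) $\operatorname{Var}\big(P_rZ_{0,r}1(0)\big)\le\eta$ for all $r\le r_0$.

Any fixed $V$ satisfies this for small $r_0$. Our aim is to obtain bounds that depend on $V$ only through $r_0$. The assumption is in force in Sections 3 and 4, where "$\eta$ small" means smaller than a constant depending on $d$ and $p$. We let $\ell_0$ be the largest scale with $8\ell_0^2\le r_0$.

The two-point function of $Z_{0,t}1$ is $c_t(z)=\mathbf E\exp\int_0^tV(z+Y_a)da$. The function $\nu_t=Vc_t$ is positive definite and increases with $t$. Since $c_t=1+\int_0^tP_{2(t-a)}\nu_a\,da$,
$$\operatorname{Var}\big(P_rZ_{0,r}1(0)\big)=\int_0^rP_{4r-2a}\nu_a(0)\,da.\tag{2.2}$$
Taking $r=2\rho$ and keeping only $a\ge\rho$ gives the first of the bounds
$$P_{2\rho}\nu_\rho(0)\lesssim\eta/\rho,\qquad\langle\nu_\rho\rangle\lesssim\eta/r_0,\qquad\rho\le r_0/2.\tag{2.3}$$
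The second follows from $\langle\nu_\rho\rangle\le\langle\nu_{r_0/2}\rangle\le P_{r_0}\nu_{r_0/2}(0)$.

Hilbert's projective distance between nonzero finite measures is
$$d_H(\mu,\mu')=\sup_{\phi,\phi'}\log\frac{\langle\mu,\phi\rangle\langle\mu',\phi'\rangle}{\langle\mu',\phi\rangle\langle\mu,\phi'\rangle},$$
with the supremum over strictly positive continuous functions. It equals the essential oscillation of $\log(d\mu/d\mu')$. It is lower semicontinuous under weak convergence and complete on probability measures.

**Theorem 2.2** (Birkhoff, see [Bu]). *Let $A$ be a linear map between spaces of continuous functions on compact sets, which preserves strict positivity. If the image of the strictly positive functions has diameter $\mathsf D$ for $d_H$, then $d_H(Af,Af')\le\tanh(\mathsf D/4)\,d_H(f,f')$.*

For $\alpha\in(0,1)$ define
$$\mathsf D_{s,t}=\sup_{f,f'}d_H(Z_{s,t}f,Z_{s,t}f'),\qquad\mathsf H_{s,t}=\sup_{f,f'}\Big[\log\frac{Z_{s,t}f}{Z_{s,t}f'}\Big]_\alpha,$$
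over strictly positive continuous $f,f'$. These are the largest oscillation and the largest Hölder seminorm of $h^1(t)-h^2(t)$, among solutions of (1) started at time $s$. If $K_{s,t}(x,y)=a(x)b(y)k(x,y)$, then
$$\mathsf D_{s,t}\le2\operatorname{osc}\log k,\qquad\mathsf H_{s,t}\le2[\log k]_\alpha.\tag{2.4}$$

## 3. Moment estimates

Throughout this section $u_t=Z_{0,t}f$ and $X_t=u_t-P_tf$, where $f\in L^p$ may change sign.

**Lemma 3.1.** *Let $r\le r_0/2$, let $\psi_t$ be deterministic with $|\psi_t|\le\Psi$, and put $A=\int_0^r|u_t\psi_t|_V^2dt$.*

(i) *For $\rho\le r_0/2$ there is a measure $\kappa_\rho$ on $\mathbb R^d$, with $\int e^{\vartheta\cdot z}\kappa_\rho(dz)\lesssim\eta\rho^{-1}e^{2|\vartheta|^2\rho}$ for all $\vartheta\in\mathbb R^d$, such that if $r\le\rho$ and $\Psi=g_\rho(\cdot-y)$, then*
$$\mathbb EA\le\int_0^r\!\!\int(P_tf)^2(y+z)\,\kappa_\rho(dz)\,dt.$$

(ii) *For general $\Psi$, $\ \mathbb EA\lesssim\eta r_0^{-1}\|\Psi\|_4^2\int_0^r\|P_tf\|_4^2\,dt$.*

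*Proof.* Let $\mathcal E_a=\exp\int_0^aV(x-x'+Y_b)db$. By (2.1), $\mathbb E[u_t(x)u_t(x')]=\mathbf E[f(x+B_t)f(x'+B'_t)\mathcal E_t]$. Writing $\mathcal E_t=1+\int_0^td\mathcal E_a$ and using the Markov property, this equals
$$P_tf(x)P_tf(x')+\mathbf E\int_0^tP_{t-a}f(x+B_a)\,P_{t-a}f(x'+B'_a)\,d\mathcal E_a.$$
Bound each product by the mean of the two squares, use the symmetry between $x$ and $x'$, and integrate in $t$. We obtain $\mathbb EA\le\int_0^r\mathcal K((P_tf)^2)dt$, where
$$\mathcal K(F)=\iint\Psi(x)\Psi(x')V(x-x')\,\mathbf E\Big[F(x)+\int_0^rF(x+B_a)\,d\mathcal E_a\Big]dx\,dx'.$$
Hölder's inequality in $x$, at fixed $x-x'$, gives $\mathcal K(F)\le\|\Psi\|_4^2\|F\|_2\langle\nu_r\rangle$. With (2.3) this proves (ii).

For (i) we may take $r=\rho$ in $\mathcal K$. Viewing $x-y$ and $x'-y$ as $B_\rho$ and $B'_\rho$, we find $\mathcal K(F)=\int F(y+z)\kappa_\rho(dz)$, where
$$\int G\,d\kappa_\rho=\mathbf E\Big[V(Y_\rho)\Big(G(B_\rho)+\int_\rho^{2\rho}G(B_a)V(Y_a)e^{\int_\rho^aV(Y_b)db}da\Big)\Big].$$
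By the Cameron–Martin formula,
$$\int e^{\vartheta\cdot z}\kappa_\rho(dz)\le e^{2|\vartheta|^2\rho}\,\mathbf E\Big[V(Y_\rho+2\vartheta\rho)\,e^{\int_\rho^{2\rho}V(Y_a+2\vartheta a)da}\Big].$$
Expanding $V$ in its Fourier series, whose coefficients are nonnegative, shows that $\mathbf E\prod_iV(Y_{a_i}+z_i)\le\mathbf E\prod_iV(Y_{a_i})$ for any deterministic $z_i$. Hence the last expectation is largest at $\vartheta=0$, where it equals $P_{2\rho}\nu_\rho(0)$. Now use (2.3). ∎

The next result says that, below the scale $\ell_0$, the flow is a small perturbation of the heat flow.

**Proposition 3.2.** *Let $\eta$ be small, $\ell\le\ell_0$ and $w$ admissible at scale $\ell$. Then*
$$\Big\|\sup_{t\le\ell^2}\|X_t\|_{w,\ell}\Big\|_{L^p(\Omega)}\lesssim\sqrt\eta\,\|f\|_{w,\ell}.$$
*The same holds with $\sigma/2$ in place of $\sigma$.*

*Proof.* The argument is identical for the two exponents. Assume $f\neq0$. Write $\|F\|_{\mathbb L}=\|w^2F\|_{L^q(\Omega\times\mathbb T^d)}$, and define
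$$b(r)=\sum_{r'\in\mathcal R_\ell}\|wP_{r'}f\|_p^2\min\big\{(r'/r)^{3\sigma/4},(r'/r)^{5\sigma/4}\big\},\qquad\varpi(t,r)=(1+t/r)^{\sigma/4}\,b(t+r).$$
The function $r^{3\sigma/4}b(r)$ is nonincreasing and $r^{5\sigma/4}b(r)$ is nondecreasing. Together with Young's inequality and (1.1), this gives the following properties.

(a) $\sum_{r\in\mathcal R_\ell}(r^\sigma b(r))^q\lesssim\|f\|_{w,\ell}^p$, and $\|wP_rf\|_p^2\lesssim b(r)$ for $r\le2\ell^2$.

(b) $\varpi$ is nonincreasing in $t$, and $\varpi(t,r)\le(1+t/r)^{-\sigma/2}b(r)$. Moreover, $\varpi(t',r)\lesssim\varpi(t,r)$ if $t'\ge t-2r$.

(c) As functions of $r$, $r^{\sigma/4}\varpi$ is nonincreasing and $r^{5\sigma/4}\varpi$ is nondecreasing.

Set
$$U=\sup_{t,r\le\ell^2}\|(P_ru_t)^2\|_{\mathbb L}\big/\varpi(t,r),$$
which is finite because $V$ is smooth.

*Step 1.* Let $I=[t,t+r]\subseteq[0,\ell^2]$, $r\le\rho\le4\ell^2$ and $|\psi_a|\le g_\rho$. For $J\subseteq I$ put $A(J)(y)=\int_J|u_a\psi_a(\cdot-y)|_V^2da$.

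By the exponential moments of $\kappa_\rho$, averaging against it has norm $\lesssim\eta/\rho$ on $\mathbb L$. So Lemma 3.1(i), applied conditionally, gives for $J=[t',t'+r']$
$$\big\|\mathbb E[A(J)\,|\,\mathcal F_{t'}]\big\|_{\mathbb L}\lesssim\frac{\eta U}\rho\int_0^{r'}\varpi(t',a)\,da\lesssim\frac{\eta U}\rho\Big(\frac{r'}r\Big)^{1-5\sigma/4}r\,\varpi(t,r).$$
The exponent exceeds $1/2$, so Lemma A.1 yields
$$\|A(I)\|_{\mathbb L}\lesssim\eta U\,\frac r\rho\,\varpi(t,r).\tag{3.1}$$

*Step 2.* We have $P_rX_t(y)=\int_0^t\langle g_{r+t-a}(\cdot-y)u_a,dW_a\rangle$. For $\rho=2^jr\le t+r$, $j\ge0$, let $I_\rho$ be the set of $a\in[0,t]$ with $\rho\le r+t-a\le2\rho$. This interval has length at most $\rho$ and starts after $t-2\rho$. On it $g_{r+t-a}\lesssim g_{2\rho}$.

By (3.1), (b) and (c), its contribution to the bracket has $\mathbb L$-norm $\lesssim\eta U\varpi(t,\rho)$. Summing over $\rho$ by (c) and applying the Burkholder–Davis–Gundy (BDG) inequality at each $y$, we get
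$$\|(P_rX_t)^2\|_{\mathbb L}\lesssim\eta U\,\varpi(t,r).\tag{3.2}$$
With (a) this implies $U\lesssim1+\eta U$. Hence $U\lesssim1$ for small $\eta$.

*Step 3.* Let $r\in\mathcal R_\ell$ and $I=[nr,(n+1)r]\subseteq[0,\ell^2]$. For $t\in I$,
$$P_rX_t=P_rX_{nr}+\int_{nr}^t\Delta P_{r/2}\,P_{r/2}X_a\,da+\int_{nr}^tP_r(u_a\,dW_a).$$
Estimate the first two terms by (3.2) and (1.1), and the third by BDG and (3.1). This gives
$$\big\|\sup_{t\in I}(P_rX_t)^2\big\|_{\mathbb L}\lesssim\eta\,\varpi(nr,r)\le\eta\,(n+1)^{-\sigma/2}b(r).$$
Raise this to the power $q$ and sum over $n$, which is possible since $q\sigma/2\ge2$. Then multiply by $r^{\sigma q}$ and sum over $r$ using (a). ∎

**Corollary 3.3.** *Let $\eta$ be small.*

(i) *For $t\le T$, $\ \mathbb E\|Z_{0,t}f\|_*^p\lesssim_{r_0,T}\|f\|_*^p$, and likewise for $\|\cdot\|_{**}$.*

(ii) *For $\tau\le\ell_0^2$, $\ \|\langle(Z_{0,\tau}-P_\tau)f,\phi\rangle\|_{L^p(\Omega)}\lesssim_{r_0}\tau^{3/8}\|f\|_*\|\phi\|_*$.*

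*Proof.* The norms $\|\cdot\|_*$ and $\|\cdot\|_{1,\ell_0}$ are equivalent, with constants depending on $r_0$. So (i) follows by iterating Proposition 3.2.

In (ii) the bracket is $\int_0^\tau|u_aP_{\tau-a}\phi|_V^2da$. On $I_\rho=[\tau-\rho,\tau-\rho/2]$, with $\rho=2^{-j}\tau$, we have $|P_{\tau-a}\phi|\le\Psi:=2^dP_\rho|P_{\rho/4}\phi|$. By (1.2), $\|\Psi\|_4^2\lesssim\rho^{-\sigma}\|\phi\|_*^2$.

Lemma 3.1(ii), (1.2) and part (i) show that the conditional expectation of the bracket over $J\subseteq I_\rho$ has $L^q(\Omega)$-norm $\lesssim_{r_0}\rho^{-\sigma}|J|^{1-\sigma}\|f\|_*^2\|\phi\|_*^2$. By Lemma A.1, the bracket over $I_\rho$ has norm $\lesssim_{r_0}\rho^{1-2\sigma}\|f\|_*^2\|\phi\|_*^2$. Sum over $\rho$ and apply BDG. ∎

**Proposition 3.4.** *Let $\eta$ be small. There is $\Lambda=\Lambda(d,p,r_0)$ such that for every probability density $f\in L^p$*
$$\mathbb E\sup_{t\ge0}e^{-\Lambda t}\langle Z_{0,t}f\rangle^{-p}\lesssim1+\|f\|_*.$$

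*Proof.* Let $\Phi(f)=1+\|f\|_{1,\ell_0}$ and $\gamma=\frac d{2p'}-\frac\sigma2>0$. For a constant $M\ge1$ to be chosen, define
$$\tau=\min\big\{\ell_0^2,\,(M/\Phi(f))^{1/\gamma}\big\},\qquad S=\tau\wedge\inf\{t:\langle u_t\rangle\notin(\tfrac12,2)\}.$$

*Step 1.* We claim that $\mathbb P(S<\tau)\lesssim\eta M^2$. The mass is a martingale, so $\mathbb P(S<\tau)\le4\,\mathbb E\int_0^S|u_t|_V^2dt$.

Pairs with $|x-x'|>\sqrt\tau$ contribute $\lesssim\eta$, because there $V\le2\eta/\tau$ and the mass is at most $2$. For the other pairs $g_{2\tau}(x-x')\gtrsim\tau^{-d/2}$. As $u,V\ge0$, they contribute at most a constant times
$$\tau^{d/2}\int\mathbb E\int_0^\tau|u_tg_\tau(\cdot-y)|_V^2\,dt\,dy\lesssim\eta\,\tau^{d/2-1}\int_0^\tau\|P_af\|_2^2\,da,$$
by Lemma 3.1(i). Interpolation between $L^1$ and $L^p$ gives $\|P_af\|_2^2\le\|P_af\|_p^{p'}\lesssim(\Phi(f)a^{-\sigma/2})^{p'}$. So the right side is $\lesssim\eta(\Phi(f)\tau^\gamma)^{p'}\le\eta M^2$.

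*Step 2.* At time $S$,
$$\langle u_S\rangle^{-p}\Phi(u_S^\pi)\le2^{p+1}\big(1+\|P_Sf\|_{1,\ell_0}+\|X_S\|_{1,\ell_0}\big).$$
We always have $1+\|P_Sf\|_{1,\ell_0}\le\Phi(f)$. On the event $\{S=\tau<\ell_0^2\}$, the bound $\|P_{r+\tau}f\|_p\lesssim(r+\tau)^{-d/(2p')}$ improves this to
$$1+\|P_Sf\|_{1,\ell_0}\lesssim\tau^{-\gamma}=\Phi(f)/M.$$
The remaining cases are $S=\ell_0^2$ and $S<\tau$. With Step 1 and Proposition 3.2,
$$\mathbb E\big[e^{-\Lambda S}\langle u_S\rangle^{-p}\Phi(u_S^\pi)\big]\lesssim\big(M^{-1}+e^{-\Lambda\ell_0^2}+\eta M^2+\sqrt\eta\big)\Phi(f).$$
Choose $M$ large, then $\eta$ small and $\Lambda$ large, so that the left side is at most $\Phi(f)/2$.

*Step 3.* Restart the construction from $u_S^\pi$ and iterate. This gives stopping times $0=S_0<S_1<\dots$, and by the strong Markov property
$$\mathbb E\big[e^{-\Lambda S_k}\langle u_{S_k}\rangle^{-p}\big]\le2^{-k}\Phi(f).$$
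Since the mass is locally bounded in time, this forces $S_k\to\infty$. On $[S_k,S_{k+1}]$ the mass is at least $\langle u_{S_k}\rangle/2$. Summing over $k$ concludes the proof. ∎

## 4. A Harnack inequality

The following estimate replaces the pointwise bounds on the kernel.

**Proposition 4.1.** *Let $\eta$ be small and $0<\alpha\le1-8d/p$. Then for $\lambda\ge1$*
$$\mathbb P\big(\mathsf D_{0,1}+\log(1+\mathsf H_{0,1})>\lambda\big)\lesssim_{r_0}\lambda^{-p/16}.$$

We first show that the normalized solution forgets the fine structure of its initial condition.

**Lemma 4.2.** *Let $\eta$ be small and $t\in[\frac14,1]$. Let $f=g_{\ell^2}(\cdot-x)$ and $f'=g_{\ell'^2}(\cdot-x')$, where $\ell'\in\{\ell,2\ell\}$ and $|x-x'|\le2\sqrt d\,\ell$. Then*
$$\big\|\,\|(Z_{0,t}f)^\pi-(Z_{0,t}f')^\pi\|_*\big\|_{L^{q/2}(\Omega)}\lesssim_{r_0}\ell^{1-3d/p}.$$

*Proof.* For every scale $\ell$ define the norm, localized at $x$,
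$$N_\ell(F)=\ell^{d/p'-\sigma}\|F\|_{w_\ell,\ell},\qquad w_\ell(y)=(1+|y-x|/\ell)^{d+1}.$$
Then $N_\ell(f)+N_\ell(f')\lesssim1$.

*Step 1.* Let $L\ge2$ be a power of two with $L\ell\le\ell_0$, and let $Z=Z_{0,L^2\ell^2}$. By (1.1), $N_{L\ell}\le C_LN_\ell$. So Proposition 3.2 and Lemma A.2 give, once $\eta$ is small depending on $L$,
$$\|N_{L\ell}(ZF)\|_{L^p(\Omega)}\le C_1\big(|\langle F\rangle|+L^{-1}N_\ell(F)\big),\qquad|\langle F\rangle|\le C_1N_\ell(F),\tag{4.1}$$
with $C_1$ independent of $L$.

*Step 2.* For a norm $N$, let $N(F\wedge G)$ be the supremum of $|\zeta(F)\zeta'(G)-\zeta(G)\zeta'(F)|$ over linear functionals $\zeta,\zeta'$ of norm at most one. By the Hahn–Banach theorem,
$$N(G)\operatorname{dist}_N(F,\mathbb RG)\le N(F\wedge G)\le2N(F)N(G).$$
Neither $F\wedge G$ nor $ZF\wedge ZG$ is affected by a change of basis of determinant one. After such a change we may assume that $\langle G\rangle=0$ and $N_\ell(F)=\operatorname{dist}_{N_\ell}(F,\mathbb RG)$. Then (4.1) and the Cauchy–Schwarz inequality give
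$$\|N_{L\ell}(ZF\wedge ZG)\|_{L^q(\Omega)}\le C_2L^{-1}N_\ell(F\wedge G),\tag{4.2}$$
with $C_2$ independent of $L$. Fix $L$ such that $C_2\le L^{1/p}$.

*Step 3.* Apply (4.2) on consecutive time intervals, at the scales $\ell,L\ell,L^2\ell,\dots$, until the scale exceeds $\ell_0/L$. This takes time at most $2\ell_0^2\le\frac14$. The last norm is equivalent to $\|\cdot\|_*$, with constants depending on $r_0$. For the remaining time use Corollary 3.3(i), with a change of basis as above. Writing $u=Z_{0,t}f$ and $u'=Z_{0,t}f'$, we obtain
$$\big\|\,\|u\wedge u'\|_*\big\|_{L^q(\Omega)}\lesssim_{r_0}\ell^{1-1/p}.$$
Since the mass is a bounded functional,
$$\|u^\pi-u'^\pi\|_*=\frac{\|\langle u'\rangle u-\langle u\rangle u'\|_*}{\langle u\rangle\langle u'\rangle}\lesssim\frac{\|u\wedge u'\|_*}{\langle u\rangle\langle u'\rangle}.$$
We have $\|f\|_*+\|f'\|_*\lesssim\ell^{-d}$. By Proposition 3.4, each inverse mass therefore has $L^p(\Omega)$-norm $\lesssim_{r_0}\ell^{-d/p}$. Hölder's inequality concludes the proof. ∎

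*Proof of Proposition 4.1.* Fix $\tau\le\ell_0^2$ and let $Z=Z_{1/4,1/4+\tau}$. Define the probability densities
$$\mu_x=K_{0,1/4}(x,\cdot)^\pi,\qquad\mu^*_y=K_{1/4+\tau,1}(\cdot,y)^\pi.$$
The families $\mu$, $\mu^*$ and the operator $Z$ are independent. By the flow property,
$$K_{0,1}(x,y)=a(x)b(y)k(x,y),\qquad k(x,y)=\langle Z\mu_x,\mu_y^*\rangle,$$
where $a,b$ are the normalizing masses. In view of (2.4), we have to control $k$.

*Step 1.* For $v$ in the grid of mesh $2^{-j}$, let $\mu_{j,v}=(Z_{0,1/4}\,g_{4^{-j}}(\cdot-v))^\pi$. Put $\mathcal D_0=\{\mu_{0,0}\}$. For $j\ge1$, let $\mathcal D_j$ consist of the differences $\mu_{j,v}-\mu_{j',v'}$ with $j'\in\{j-1,j\}$ and $|v-v'|\le2\sqrt d\,2^{-j}$. It has $\lesssim2^{dj}$ elements. Set
$$\mathcal S=\sum_{j\ge0}2^{\alpha j}\Big(\sum_{F\in\mathcal D_j}\|F\|_*^p\Big)^{1/p}.$$
Bound the $\ell^p$-norm by the $\ell^{q/2}$-norm and use Lemma 4.2. For $j=0$ use Corollary 3.3(i) and Proposition 3.4 instead. This gives
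$$\|\mathcal S\|_{L^{q/2}(\Omega)}\lesssim_{r_0}\sum_j2^{j(\alpha+4d/p-1+3d/p)}\lesssim1.$$
Define $\mathcal D_j^*$ and $\mathcal S^*$ in the same way from the adjoint of $Z_{1/4+\tau,1}$. They obey the same bound.

Let $x_j$ be $x$ rounded down to the grid. By continuity of the kernel, $\mu_{j,x_j}\to\mu_x$ uniformly. Hence $\mu_x$ is a series with one term from each $\mathcal D_j$. If $|x-x'|\le2^{-i}$ and $i\ge1$, then $\mu_x-\mu_{x'}$ is a series with at most two signed terms from each $\mathcal D_j$, $j\ge i$.

Now let $\mathcal B$ be a random continuous bilinear form on $C(\mathbb T^d)$, built from the noise on the middle interval, and suppose that $\|\mathcal B(F,G)\|_{L^p(\Omega)}\le\Gamma\|F\|_*\|G\|_*$. Bound the maximum of $|\mathcal B|$ over $\mathcal D_i\times\mathcal D_j^*$ by its $\ell^p$-norm. Conditionally on the two outer intervals, the $C^\alpha$-norm of $(x,y)\mapsto\mathcal B(\mu_x,\mu_y^*)$ then has $L^p$-norm $\lesssim\Gamma\mathcal S\mathcal S^*$. By independence,
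$$\big\|\,\|\mathcal B(\mu_\cdot,\mu^*_\cdot)\|_{C^\alpha}\big\|_{L^{q/2}(\Omega)}\lesssim_{r_0}\Gamma.\tag{4.3}$$

*Step 2.* Shift time so that the middle interval is $[0,\tau]$. For $z\in\mathbb R^d$, let $Z^z$ be the solution operator on it for the sheared noise $W(da,\cdot-az/\tau)$. It has the same law as $Z$. Define
$$F_z=\langle Z^z\mu_x,\mu_y^*(\cdot-z)\rangle,\qquad G_z=\langle P_\tau\mu_x,\mu_y^*(\cdot-z)\rangle.$$
Thus $F_0=k(x,y)$ and $G_0\lesssim\tau^{-d/2}$. With $Q=[0,1]^d$, we also have $\int_QG_z\,dz=\int_QG_{2z}\,dz=1$.

By (2.1), $Z^zf(y'+z)$ is given by the same formula as $Zf(y')$, with the drift $z/\tau$ added to $B$. The Cameron–Martin formula therefore gives
$$F_z=\int\mu_y^*(y')\,\mathbf E\big[\Xi\,e^{z\cdot B_\tau/2\tau-|z|^2/4\tau}\big]dy',$$
where $\Xi\ge0$ is the integrand in (2.1) for $Z\mu_x(y')$, which does not depend on $z$. By Cauchy–Schwarz,
$$F_z^2\le e^{|z|^2/2\tau}F_0F_{2z}.\tag{4.4}$$

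*Step 3.* Let $E_z=\sup_{x,y}|F_z-G_z|$. The norm $\|\cdot\|_*$ is translation invariant. So Corollary 3.3(ii) and (4.3) give $\|E_z\|_{L^{q/2}(\Omega)}\lesssim_{r_0}\tau^{3/8}$ for every $z$. Since $|\langle P_\tau F,G\rangle|\lesssim\tau^{-\sigma}\|F\|_*\|G\|_*$, they also show that $\|k\|_{C^\alpha}$ has $L^{q/2}(\Omega)$-norm $\lesssim_{r_0}\tau^{-\sigma}$.

By Markov's inequality, outside an event of probability $\lesssim_{r_0}\tau^{p/16}$,
$$E_0+\int_Q(E_z+E_{2z})\,dz\le\tfrac12,\qquad\|k\|_{C^\alpha}\le\tau^{-1}.$$
In that case (4.4) yields, for all $x,y$,
$$\tfrac14\le\Big(\int_QF_z\,dz\Big)^2\le e^{d/2\tau}F_0\int_QF_{2z}\,dz\le\tfrac32\,e^{d/2\tau}k(x,y).$$
Hence $\frac16e^{-d/2\tau}\le k\le\tau^{-1}$ and $[\log k]_\alpha\le6\tau^{-1}e^{d/2\tau}$. By (2.4), $\mathsf D_{0,1}+\log(1+\mathsf H_{0,1})\lesssim1/\tau$. Choosing $\tau$ proportional to $1/\lambda$ proves the claim for large $\lambda$, which suffices. ∎

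## 5. Synchronization for critical SPDEs

**Theorem 5.1.** *Let $d,n\ge1$ and $\alpha\in(0,1)$. There is $\eta=\eta(d,n,\alpha)>0$ with the following property. For every $r_0\in(0,1]$ there are $C,c>0$ such that, for every $V$ satisfying Assumption 2.1:*

(i) *For $t\ge1$, with suprema over all pairs of continuous initial conditions for (1),*
$$\mathbb E\sup\operatorname{osc}\big(h^1(t)-h^2(t)\big)^n\le Ce^{-ct},\qquad\mathbb P\Big(\sup\,[h^1(t)-h^2(t)]_\alpha>e^{-ct}\Big)\le Ct^{-2n}.$$

(ii) *There is a stationary adapted process $\bar u_t$ of probability densities, with $(Z_{s,t}\bar u_s)^\pi=\bar u_t$, such that*
$$\mathbb E\sup_{f>0}d_H(Z_{s,t}f,\bar u_t)^n\le Ce^{-c(t-s)},\qquad t-s\ge1.$$

*Proof.* Take $p=\max\{128,\,32n,\,8d/(1-\alpha)\}$ and $\eta$ small accordingly. By Proposition 4.1, $\mathbb E\mathsf D_{0,1}^n\le C$. Hence $\mathbb E\tanh^n(\mathsf D_{0,1}/4)\le e^{-c}$, with constants independent of $V$. Theorem 2.2 gives
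$$\mathsf D_{0,t}\le\mathsf D_{0,1}\prod_{i=1}^{\lfloor t\rfloor-1}\tanh(\mathsf D_{i,i+1}/4).$$
The factors are independent, which proves the first bound.

The map $f\mapsto(Z_{t-1,t}f(y),Z_{t-1,t}f(y'))$ has an image of diameter at most $\mathsf H_{t-1,t}|y-y'|^\alpha$. Applying Theorem 2.2 to it gives
$$\mathsf H_{0,t}\le\tfrac14\mathsf H_{t-1,t}\,\mathsf D_{0,t-1},\qquad t\ge2.$$
The second bound follows from the first and Proposition 4.1, after decreasing $c$.

For (ii), the flow property gives
$$\mathsf R_{s,t}:=\sup_{s'\le s}\ \sup_{f,f'>0}d_H(Z_{s',t}f',Z_{s,t}f)\le\mathsf D_{s,t}.\tag{5.1}$$
So $(Z_{s,t}1)^\pi$ is almost surely Cauchy for $d_H$ as $s\to-\infty$. Its limit $\bar u_t$ has the stated properties. ∎

We now remove the regularization. Call a sequence $V_j$ *convergent* if it satisfies Assumption 2.1 with fixed $\eta,r_0$, and if
$$\lim_{j\to\infty}\mathbb E\big[\langle Z^j_{0,t}f,\phi\rangle\langle Z^j_{0,t}f',\phi'\rangle\big]\tag{5.2}$$
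exists for all $t>0$ and all smooth $f,f',\phi,\phi'$. Let $\mathcal X$ be the set of probability measures with $\|\mu\|_*<\infty$, for $p$ as in the previous proof.

**Theorem 5.2.** *Let $V_j$ be convergent, with $\eta$ as in Theorem 5.1.*

(i) *The measures $K^j_{s,t}(x,y)\,dx\,dy$ converge in finite-dimensional distributions to random measures $\mathsf Z_{s,t}$, whose law is determined by the limits (5.2). They act on $\mathcal X$, and $\mathsf Z_{t,t'}\mathsf Z_{s,t}\mu=\mathsf Z_{s,t'}\mu$ almost surely for each $\mu\in\mathcal X$ and $s<t<t'$.*

(ii) *Fix $t\ge1$. Almost surely, for all continuous $h_0^1,h_0^2$, the measures $\mathsf Z_{0,t}e^{h_0^1}$ and $\mathsf Z_{0,t}e^{h^2_0}$ are equivalent, and the logarithm $h^1(t)-h^2(t)$ of their relative density lies in $C^\alpha$. The bounds of Theorem 5.1(i) hold. In particular, along integer times,*
$$\limsup_{m\to\infty}\frac1m\log\sup_{h_0^1,h_0^2}[h^1(m)-h^2(m)]_\alpha\le-c\qquad\text{almost surely.}$$

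(iii) *Theorem 5.1(ii) holds at integer times, with $\bar u_t\in\mathcal X$. The law of $\bar u_0$ is the unique invariant measure of the Markov chain $\mu\mapsto(\mathsf Z_{0,1}\mu)^\pi$ on $\mathcal X$.*

(iv) *The stationary solutions $\bar u_0^j$ converge in law to $\bar u_0$. The growth rates $\lim_m\frac1m\mathbb E\log\langle Z^j_{0,m}1\rangle$ converge to that of $\mathsf Z$, which is finite.*

*Proof. Step 1: convergence.* The total masses have mean one, so the measures are tight. It suffices to show that $\mathbb E\,\Theta(\xi^j)$ is Cauchy, where $\Theta\in C_b^3$ and $\xi^j=(\langle Z^j_{s_i,t_i}f_i,\phi_i\rangle)_{i\le N}$ for smooth $f_i,\phi_i$.

Partition time into $O(1/\tau)$ intervals of length at most $\tau\le\ell_0^2$, with all $s_i,t_i$ among the endpoints. Replace $Z^j$ by an independent $Z^{j'}$ on one interval $I$ at a time. Given the noise outside $I$, the vector has the form $\xi^0+\delta$, where $\delta_i$ is either zero or
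$$\delta_i=\langle(Z_I-P_{|I|})F_i,G_i\rangle.$$
Here $F_i$ and $G_i$ are forward and backward solutions. By Corollary 3.3(i), their $\|\cdot\|_{**}$-norms are uniformly bounded in $L^p(\Omega)$.

Expand $\Theta$ around $\xi^0$. The first order term has mean zero. By Corollary 3.3(ii), the third order remainder is $O(\tau^{9/8})$.

The conditional covariances of $\delta$ are quadrilinear forms in the $F_i,G_i$. By Corollary 3.3(ii) they are bounded for $\|\cdot\|_*$, uniformly in $j$, and by (5.2) they converge on smooth functions. By compactness they converge uniformly on sets bounded for $\|\cdot\|_{**}$. So for fixed $\tau$ the second order terms for $j$ and $j'$ agree in the limit. Altogether,
$$\limsup_{j,j'\to\infty}|\mathbb E\,\Theta(\xi^j)-\mathbb E\,\Theta(\xi^{j'})|=O(\tau^{1/8}),$$
and we let $\tau\to0$. The same argument compares two sequences with the same limits (5.2).

*Step 2: the flow.* The limit has stationary independent increments. By Fatou's lemma, Corollary 3.3(i) and Proposition 3.4 (at fixed times) hold for $\mathsf Z$ and continuous $f$. Hence
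$$\mathsf Z_{s,t}\mu:=\lim_{r\to0}\mathsf Z_{s,t}P_r\mu$$
exists for $\mu\in\mathcal X$, in probability for the norm $\|\cdot\|_*$. It is a nonzero measure and is continuous in probability in $\mu$. By independence, the same is true for random $\mu$ determined by the flow before time $s$.

For smooth $f$, Corollary 3.3(i) and (1.2) give, uniformly in $j$,
$$\mathbb E\|Z^j_{s,t'}f-Z^j_{t,t'}P_rZ^j_{s,t}f\|_*=O(r^{\sigma/4}).$$
For fixed $r$ this passes to the limit $j\to\infty$. Letting $r\to0$ proves the flow property for smooth $f$, and by continuity on $\mathcal X$.

*Step 3: synchronization.* On nonzero measures, $\mathsf D_{s,t}$ is a lower semicontinuous function of the flow. So is $\mathsf R_{s,t}$, with $s'$ restricted to integers. So is $\mathsf H_{s,t}$, by the Arzelà–Ascoli theorem: a sequence of log-densities with bounded seminorms, between measures whose masses converge to positive limits, has a uniformly convergent subsequence.

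Therefore the bounds on $\mathsf D$, $\mathsf H$ and $\mathsf R$ pass to the limit. Moreover $\mathsf H_{0,t}<\infty$ almost surely, because $\mathsf H^j_{0,t}\le\mathsf H^j_{t-1,t}$ is tight. With the Borel–Cantelli lemma this proves (ii).

As before, $(\mathsf Z_{s,t}1)^\pi$ converges for $d_H$ to some $\bar u_t$, with $\sup_fd_H(\mathsf Z_{s,t}f,\bar u_t)\le\mathsf R_{s,t}$. For probability measures, $|\mu-\mu'|\le(e^{d_H(\mu,\mu')}-1)\mu'$. Hence $\bar u_t\in\mathcal X$, and the convergence also holds for $\|\cdot\|_*$. The flow property then gives $(\mathsf Z_{s,t}\bar u_s)^\pi=\bar u_t$.

By lower semicontinuity, $d_H(\mathsf Z_{s,t}\mu,\bar u_t)\le\mathsf R_{s,t}$ almost surely for every $\mu\in\mathcal X$. This shows that the invariant measure is unique, and proves (iii).

*Step 4: convergence of longtime quantities.* The measures $(Z^j_{-m,0}1)^\pi$ approximate $\bar u^j_0$ uniformly in $j$, and converge in law for fixed $m$. Hence $\bar u_0^j\to\bar u_0$ in law.

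Let $a^j_m=\mathbb E\log\langle Z^j_{0,m}1\rangle$. By the positive and negative moment bounds, it converges to the same quantity for $\mathsf Z$. Furthermore,
$$a^j_{m+1}-a^j_m=\mathbb E\log\langle Z^j_{0,1}(Z^j_{-m,0}1)^\pi\rangle$$
differs from $\mathbb E\log\langle Z^j_{0,1}\bar u^j_0\rangle$ by at most $\mathbb E\mathsf D^j_{-m,0}$. This tends to zero uniformly in $j$, so the limits in $j$ and $m$ can be exchanged. ∎

## 6. Examples

### 6.1. Space-time white noise in dimension two

Let $R=\varphi*\varphi(-\cdot)$ for some $0\le\varphi\in C_c^\infty(\mathbb R^2)$ of integral one. Let $R_\varepsilon$ be the periodization of $\varepsilon^{-2}R(\cdot/\varepsilon)$, and $V_\varepsilon=\beta^2R_\varepsilon$.

**Theorem 6.1.** *Fix $\theta\in\mathbb R$, $n\ge1$ and $\alpha\in(0,1)$.*

(i) *There is $\varepsilon_0>0$ such that the conclusions of Theorem 5.1 hold, with the same constants, for all $\varepsilon\le\varepsilon_0$ and all $\beta$ with $4\pi/\beta^2\ge\log(1/\varepsilon)-\theta$.*

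(ii) *Under (3), all conclusions of Theorem 5.2 hold as $\varepsilon\to0$. The limit is not deterministic. It depends on $\theta$ and $R$ only through*
$$\theta_*=\theta+\iint R(x)R(x')\log\frac1{|x-x'|}\,dx\,dx'.$$

The limit in (ii) is the periodic counterpart of the critical stochastic heat flow.

*Proof.* (i) We have $V_\varepsilon(z)\le C\beta^2|z|^{-2}$, which gives Assumption 2.1(i) for small $\varepsilon$. Next,
$$\sup_zP_{2a}R_\varepsilon(z)=P_{2a}R_\varepsilon(0)\le\min\Big\{C\varepsilon^{-2},\ \frac1{8\pi a}+C\Big\}.\tag{6.1}$$
Consequently, for $r\le1$,
$$\beta^{-2}-\int_0^rP_{2a}R_\varepsilon(0)\,da\ge\frac1{8\pi}\log\frac1{r\vee\varepsilon^2}-C_\theta.$$
Expanding the exponential in $c_r$ (Khasminskii's lemma) gives $\sup c_r\le(1-\int_0^rP_{2a}V_\varepsilon(0)\,da)^{-1}$ whenever the integral is less than one. By (2.2), for small $r$ and $\varepsilon$,
$$\operatorname{Var}\big(P_rZ_{0,r}1(0)\big)\le C\beta^2\sup c_r\le\frac{C}{\log\big(1/(r\vee\varepsilon^2)\big)}.$$
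So Assumption 2.1 holds for any given $\eta$, once $r_0$ and $\varepsilon_0$ are small.

(ii) We must verify (5.2). This is the classical convergence to a point interaction [AGHH, BC], which we carry out on the torus.

The second moments are matrix elements of $e^{tH_\varepsilon}$, where $H_\varepsilon=\Delta_x+\Delta_y+V_\varepsilon(x-y)$. This operator preserves the spaces of functions $e^{2\pi im\cdot y}F(x-y)$, $m\in\mathbb Z^2$. On such a space the free resolvent at $\lambda$ is convolution with
$$G_m(z)=\sum_k\frac{e^{2\pi ik\cdot z}}{\lambda+4\pi^2(|k|^2+|m-k|^2)}.$$
Writing this as a time integral of heat kernels shows that $|G_m|\le G_0$. The Fourier coefficients of $G_m-G_0$ are $O(|k|^{-3})$. Hence
$$G_m(z)=\frac1{4\pi}\log\frac1{|z|}+\gamma_m+o(1)\quad\text{as }z\to0,$$
for some constant $\gamma_m$.

Let $T_\varepsilon=\beta^{-2}-R_\varepsilon^{1/2}G_mR_\varepsilon^{1/2}$. By Schur's test and (6.1),
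$$\|R_\varepsilon^{1/2}G_mR_\varepsilon^{1/2}\|\le G_0*R_\varepsilon(0)\le\frac1{8\pi}\log\frac1{\lambda\varepsilon^2}+C,\qquad1\le\lambda\le\varepsilon^{-2}.$$
So there is $\lambda_0$ such that $T_\varepsilon\ge1$ for $\lambda\ge\lambda_0$, all $m$ and all small $\varepsilon$. In particular $H_\varepsilon\le\lambda_0$. For $\lambda=\lambda_0+1$,
$$(\lambda-H_\varepsilon)^{-1}=G_m+G_mR_\varepsilon^{1/2}\,T_\varepsilon^{-1}R_\varepsilon^{1/2}G_m.$$

Rescale the support of $R_\varepsilon$ to that of $R$, and let $\Pi$ be the projection onto the unit vector $\sqrt R$. By (3), in operator norm,
$$T_\varepsilon=\frac{\log(1/\varepsilon)}{4\pi}(1-\Pi)+T+o(1),$$
where $T$ is bounded and $\langle\sqrt R,T\sqrt R\rangle=-\theta_*/4\pi-\gamma_m=:\varrho_m\ge1$. Inverting by blocks gives $T_\varepsilon^{-1}\to\Pi/\varrho_m$.

Since $G_m\in L^2$, the rescaled $R_\varepsilon^{1/2}G_mF$ converges to $(G_mF)(0)\sqrt R$, uniformly over $\|F\|_2\le1$. Thus the resolvent converges in norm on each space. Its limit is a nonzero rank one perturbation of $G_m$ determined by $\theta_*$.

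Finally, $e^{tH_\varepsilon}$ is obtained by applying to the resolvent the function $x\mapsto e^{t(\lambda-1/x)}$, which is continuous on $[0,1]$. So it converges strongly, and its limit differs from the free semigroup. ∎

### 6.2. Scale-invariant noise and weak coupling in higher dimensions

**Theorem 6.2.** *Let $d\ge3$. If $\eta$ is small depending on $d$, then Assumption 2.1(i) implies Assumption 2.1(ii) with $C_d\eta$ in place of $\eta$. In particular, for small $\kappa>0$, Theorems 5.1 and 5.2 apply to*
$$V_\varepsilon=\kappa\int_\varepsilon^1a^{d/2-2}g_a\,da,\qquad\varepsilon\to0,$$
*whose limit behaves like a multiple of $\kappa|z|^{-2}$ at the origin.*

*Proof.* Fix $r\le r_0$ and let $F(z)=1+r^{1/4}|z|^{-1/2}$. By Young's inequality, $VF\lesssim\eta(r^{-1}+r^{1/4}|z|^{-5/2})$. Since $d>5/2$,
$$P_a|\cdot|^{-5/2}(z)\lesssim(a+|z|^2)^{-5/4},\qquad a\le4.$$
Therefore $\int_0^rP_{2a}(VF)\,da\lesssim\eta F$. Expanding the exponential gives $c_r\le2F$ for small $\eta$. Then (2.2) is at most a constant times $\eta$.

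The stated $V_\varepsilon$ is smooth, positive definite and at most $C\kappa|z|^{-2}$. It increases as $\varepsilon$ decreases. So (5.2) holds for nonnegative test functions by monotone convergence and Corollary 3.3, and in general by linearity. ∎

**Remark 6.3.** Consider (1) on a torus of large side $L$, with a fixed compactly supported covariance $\beta^2R\ge0$. Diffusive rescaling turns it into (1) on $\mathbb T^d$ with $V(z)=\beta^2L^2R(Lz)$. Our results then give
$$\mathbb E\sup\operatorname{osc}\big(h^1(t)-h^2(t)\big)\le Ce^{-ct/L^2},\qquad t\ge L^2,$$
with constants independent of $L$. In $d\ge3$ this holds for small $\beta$ and all large $L$. In $d=2$, with $R$ as in Section 6.1, it holds up to the crossover length $L\le e^{\theta+4\pi/\beta^2}$, with constants that depend on $\theta$ but not on $\beta$.

## Appendix A

The first lemma is a special case of the stochastic sewing lemma [Lê].

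**Lemma A.1.** *Let $\|\cdot\|$ be the norm of $L^q(\Omega)$ or of the space $\mathbb L$. Let $a_t$ be adapted with $\sup_{t\in I}\|a_t\|<\infty$, and put $A(J)=\int_Ja_t\,dt$. Suppose that for some $\gamma>1/2$ and all intervals $J\subseteq I$,*
$$\|\mathbb E[A(J)\,|\,\mathcal F_{\inf J}]\|\le\Gamma\,(|J|/|I|)^\gamma.$$
*Then $\|A(I)\|\lesssim_\gamma\Gamma$.*

*Proof.* By the inequalities of Burkholder and Minkowski, martingale differences satisfy $\|\sum d_i\|^2\lesssim\sum\|d_i\|^2$. Let $\Sigma_n$ be the sum of $\mathbb E[A(J)\,|\,\mathcal F_{\inf J}]$ over the $2^n$ dyadic subintervals of $I$.

Both $\Sigma_{n+1}-\Sigma_n$ and $A(I)-\Sigma_n$ are sums of $2^n$ martingale differences. Their terms have norms $\lesssim\Gamma2^{-n\gamma}$ and $O(2^{-n})$ respectively. So $\Sigma_n\to A(I)$, and $\|A(I)\|\lesssim\Gamma+\sum_n\Gamma2^{n(1/2-\gamma)}$. ∎

**Lemma A.2.** *Let $N_\ell$ be as in the proof of Lemma 4.2, and let $L\ge2$ with $L\ell\le1$. Then, with constants independent of $L$,*
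$$|\langle F\rangle|\lesssim N_\ell(F),\qquad N_{L\ell}(P_{L^2\ell^2}F)\lesssim|\langle F\rangle|+L^{-1}N_\ell(F).$$

*Proof.* Assume $N_\ell(F)=1$ and put $\phi=P_{\ell^2}F$. Then $\ell^{d/p'}\|w_\ell\phi\|_p\le1$, and Hölder's inequality gives
$$\int|\phi(z)|\,(1+|z-x|/\ell)\,dz\lesssim1.\tag{A.1}$$
This proves the first claim.

Let $t=(L^2-1)\ell^2$. By (1.1), it remains to bound $(L\ell)^{d/p'}\|w_{L\ell}P_t\phi\|_p$. Split $\phi=\phi_1+\phi_2$, where $\phi_1$ is the restriction to $|z-x|\le L\ell$.

Outside this ball $w_{L\ell}\lesssim L^{-d-1}w_\ell$. So by (1.1), $\phi_2$ contributes $\lesssim L^{d/p'-d-1}\le L^{-1}$.

For $\phi_1$ write
$$P_t\phi_1=\langle\phi_1\rangle\,g_t(\cdot-x)+\int\phi_1(z)\big(g_t(\cdot-z)-g_t(\cdot-x)\big)dz.$$
In the norm under consideration, $g_t(\cdot-x)$ is bounded and the difference of kernels is $\lesssim|z-x|/(L\ell)$. By (A.1), the integral contributes $\lesssim L^{-1}$, and $|\langle\phi_1\rangle-\langle F\rangle|\lesssim L^{-1}$. ∎
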